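\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{qtn}[thm]{Question}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\De}{\Delta}
\newcommand{\la}{\lambda}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calF}{\mathcal{F}}

\title[Nonlinear Monodromy]{Nonlinear Monodromy of Geodesic Submanifolds in Hyperbolic Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a finite-volume hyperbolic manifold of dimension at least $3$. We show that a non-elementary action of $\pi_1(M)$ on a Gromov hyperbolic space, or on the circle, remains non-elementary on every finite-volume totally geodesic submanifold of dimension at least $2$, apart from those lying in finitely many proper ones. With exceptions of the same kind, killing the fundamental group of a single geodesic submanifold produces a group with Kazhdan's property (T). The proofs combine equidistribution with random walks, bounded cohomology, and spectral gaps.
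\end{abstract}

\maketitle

\section{Introduction}\label{sec:Intro}

\noindent In this paper $M=\Ga\backslash\Hy^n$ is a connected, oriented, complete hyperbolic manifold of finite volume, with $n\ge3$. A \emph{geodesic submanifold} is an immersed manifold $Z=\Ga_P\backslash P$ of finite volume, where $P\subset\Hy^n$ is a totally geodesic subspace with $2\le\dim P\le n-1$ and $\Ga_P=\pi_1(Z)$ is its stabilizer in $\Ga$. A property holds for \emph{almost all} geodesic submanifolds if there is a finite list of geodesic submanifolds such that every exception is contained in a member of the list. It then holds for all but finitely many maximal ones. We study the following question.

\begin{qtn}\label{qtn:Main}
Suppose that $\pi_1(M)$ acts non-elementarily on a negatively curved space or on the circle. Does $\pi_1(Z)$ act non-elementarily for almost all geodesic submanifolds $Z$?
\end{qtn}

\noindent The answer is yes, in every dimension and codimension. We first explain where the question comes from.

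\medskip

Bader, Fisher, Miller and Stover proved that $M$ is arithmetic if it has infinitely many maximal geodesic submanifolds \cite{BFMS}. Margulis and Mohammadi obtained this independently for closed $3$-manifolds \cite{MM}. So Question \ref{qtn:Main} is really about arithmetic manifolds. Both proofs go through a superrigidity theorem. For suitable algebraic targets, an unbounded Zariski dense representation of $\Ga$ either extends to the ambient Lie group or is Zariski dense on all but finitely many maximal geodesic submanifolds. This has since been extended to more algebraic targets \cite{BMSU,Rich} and studied in infinite volume \cite{Miller}.

In these results the geodesic submanifolds make $\Ga$ behave like a lattice of higher rank. Higher rank lattices are also rigid in several nonlinear ways. Their actions on hyperbolic spaces \cite{Haettel} and on the circle \cite{Ghys,BM} are severely restricted, they have property (T), and their normal subgroups obey Margulis' theorem \cite{Margulis}. The arguments of \cite{BFMS} use algebraic subgroups of the target, so they do not apply to such statements. Our first result is the analogue for hyperbolic spaces. An isometric action is \emph{non-elementary} if it contains two loxodromic elements with disjoint pairs of fixed points.

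\begin{thm}\label{thm:Hyp}
Let $\pi_1(M)$ act non-elementarily on a separable geodesic Gromov hyperbolic space. Then $\pi_1(Z)$ acts non-elementarily for almost all geodesic submanifolds $Z$.
\end{thm}

Neither the space nor the action needs to be proper. For instance, the theorem applies to the monodromy of a surface bundle over $M$; see \S\ref{sec:Exs}. The result for the circle comes from a Lefschetz theorem in bounded cohomology.

\begin{thm}\label{thm:Bdd}
A nonzero class in $H^2_b(\pi_1(M);\R)$ has nonzero restriction to $\pi_1(Z)$ for almost all geodesic submanifolds $Z$.
\end{thm}

An orientation-preserving action on the circle has an invariant probability measure exactly when its real bounded Euler class vanishes (see \cite[Ch.\ 10]{Frigerio}). This gives:

\begin{cor}\label{cor:Circle}
Let $\pi_1(M)$ act on the circle by orientation-preserving homeomorphisms with no invariant probability measure. Then $\pi_1(Z)$ has no invariant probability measure for almost all geodesic submanifolds $Z$.
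\end{cor}

\medskip

So far the exceptional submanifolds depend on the action. In the next theorem they depend only on $M$ and on a bound for an index. We write $\langle\!\langle\De\rangle\!\rangle$ for the normal closure of $\De$ in $\Ga$.

\begin{thm}\label{thm:T}
Fix $e\ge1$. For almost all geodesic submanifolds $Z$ of $M$, and every subgroup $\De\le\pi_1(Z)$ of index at most $e$, the group $\pi_1(M)/\langle\!\langle\De\rangle\!\rangle$ has property (T).
\end{thm}

Groups with property (T) have finite abelianization. Hence $H_1(Z;\Q)\to H_1(M;\Q)$ is onto for almost all $Z$, including surfaces of arbitrarily large codimension. This should be compared with the Lefschetz properties of Bergeron and Clozel \cite{BC}, which concern congruence manifolds and use all Hecke translates of a submanifold together. Here a single submanifold suffices, and $M$ need not be congruence.

We also obtain a partial normal subgroup theorem.

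\begin{thm}\label{thm:Cover}
Fix $e\ge1$, and let $Q$ be an infinite quotient of $\pi_1(M)$. Suppose that $Q$ does not have property (T), or that $Q$ embeds coarsely in Hilbert space. Then the image of $\pi_1(Z)$ in $Q$ has more than $e$ elements for almost all geodesic submanifolds $Z$.
\end{thm}

All amenable, hyperbolic and linear groups embed coarsely in Hilbert space \cite{NY,GHW}. The theorem leaves out only Kazhdan groups with no such embedding, like those of Gromov \cite{GromovRandom}.

\medskip

Each proof argues by contradiction. A sequence of exceptions equidistributes in $M$, and each exception satisfies a constraint that passes to the limit but fails for Haar measure. There are three such constraints.

The first is \emph{Backtracking}, proved in \S\ref{sec:Back}. If $\pi_1(Z)$ is elementary, then with probability at least $1/4$ two random segments leaving a point of $Z$ have images that fail to diverge.

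The second is the vanishing of a cocycle along hyperbolic planes. \emph{Three-Point Rigidity}, proved in \S\ref{sec:Three}, shows that this kills the whole bounded class, because any three points at infinity lie on a circle.

The third is \emph{Concentration}, proved in \S\ref{sec:Conc}. A Lipschitz map from $Z$ to Hilbert space sends a definite fraction of $Z$ into a ball of bounded radius.

Several of the ideas are borrowed. Using equidistribution to produce a limiting object invariant under a simple subgroup is the strategy of \cite{BFMS}. That expanders in a group force property (T) and obstruct coarse embeddings is due to Gromov \cite{GromovRandom}. The link between spectral gaps and restriction of cohomology is central to \cite{BC}. The discretization in \S\ref{sec:Back} is a simple form of that of Lyons and Sullivan \cite{LS}, and the restriction of a boundary cocycle in \S\ref{sec:Three} follows Burger and Iozzi \cite{BI}.

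\medskip

\noindent We do not prove a full normal subgroup theorem. The following is not settled by our methods.

\begin{qtn}
Does Theorem \ref{thm:Cover} hold for every infinite quotient $Q$, for instance when $n=3$?
\end{qtn}

\section{Background on geodesic submanifolds}\label{sec:Background}

This section fixes notation and records the facts about equidistribution and spectral gaps that we need.

\subsection{Equidistribution}

Let $G=\SO_0(n,1)$ and $Y=\Ga\backslash G$, with invariant probability measure $m$. Fix a point $o$, with stabilizer $K$, and a flag of totally geodesic subspaces $o\in\Hy^2\subset\dots\subset\Hy^n$. Let $L_k$ be the stabilizer of $\Hy^k$ in $G$, and $W_k=\SO_0(k,1)\le L_k$. Let $(a_t)\le W_2$ be a one-parameter group of translations along a geodesic through $o$.

Let $Z=\Ga_P\backslash P$ be a geodesic submanifold with $P=g\Hy^k$. For a finite index subgroup $\De\le\Ga_P$, let $\mu_\De$ be the $L_k$-invariant probability measure on $\De\backslash gL_k$. Its image in $Y$ does not depend on $\De$, and we call it $m_Z$. These measures are $W_2$-invariant.

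A sequence $(Z_i)$ is \emph{generic} if each geodesic submanifold contains only finitely many of its terms. There are countably many geodesic submanifolds. So if a property does not hold for almost all of them, then it fails along a generic sequence.

\begin{prop}\label{prop:Equi}
If $(Z_i)$ is generic, then $\Ga$ is arithmetic and $m_{Z_i}\to m$ weakly.
\end{prop}

\begin{proof}
The $Z_i$ cannot lie in finitely many maximal geodesic submanifolds, so $\Ga$ is arithmetic by \cite[Thm.\ 1.1]{BFMS}.

We may assume that all $Z_i$ have dimension $k$. By \cite[Lem.\ 3.2]{BFMS}, $m_{Z_i}$ is the average over $K\cap L_k$ of the translates of a homogeneous $W_k$-ergodic measure $m_i'$. It suffices to show that every weak-$*$ limit of $(m_i')$ is $m$. We use the theorem of Mozes and Shah \cite{MS} in the form \cite[Thm.\ 3.3]{BFMS}. It says that such a limit is the invariant probability measure on a closed orbit $\Ga hS$ with $S\ge W_k$, and that along the subsequence the support of $m_i'$ eventually lies in $\Ga hSg_i$ for some $g_i\in G$.

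Suppose $S\ne G$. Then $P'=hSo$ covers a geodesic submanifold $Z'$, again by \cite[Lem.\ 3.2]{BFMS}. Let $\Ga h_i$ be a point in the support of $m_i'$. The connected set $h_iW_k$ lies in a single coset $\ga hSg_i$. Hence the lift $h_i\Hy^k$ of $Z_i$ stays at bounded distance from $\ga P'$, and so is contained in it. Thus $Z_i\subset Z'$ for infinitely many $i$, a contradiction.
\end{proof}

We will also use the Howe--Moore theorem \cite{HM}: in a unitary representation of $G$ without nonzero invariant vectors, all matrix coefficients vanish at infinity. In particular, a $W_2$-invariant vector in any unitary representation of $G$ is $G$-invariant.

\subsection{Spectral gaps}

Clozel's theorem \cite{Clozel}, which builds on work of Selberg and of Burger and Sarnak, gives the following. Let $\mathbf H$ be a simply connected almost $\Q$-simple group and $\De$ a congruence subgroup. Then the representation of a noncompact simple factor of $\mathbf H(\R)$ on $L^2_0(\De\backslash\mathbf H(\R))$ is isolated from the trivial representation, by an amount depending only on $\dim\mathbf H$. See \cite[\S4]{EMMV} for the uniformity.

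\begin{lemma}\label{lem:Gap}
Let $\Ga$ be arithmetic. There are a lattice $\Ga^0<G$ commensurable with $\Ga$ and a number $\la_*>0$ with the following property. For every geodesic submanifold $\Ga_P\backslash P$, the Laplacian on $L^2_0(\Ga^0_P\backslash P)$ has spectrum in $[\la_*,\infty)$.
\end{lemma}

\begin{proof}
There are a simply connected semisimple $\Q$-group $\mathbf G$ and a surjection $\mathbf G(\R)\to G$ with compact kernel such that the image $\Ga^0$ of $\mathbf G(\Z)$ is commensurable with $\Ga$.

Let $k=\dim P$, and let $\mathbf L$ be the identity component of the Zariski closure of the stabilizer of $P$ in $\mathbf G(\Z)$. By Borel density, $\mathbf L(\R)$ is, up to isogeny and finite index, the product of $\SO_0(k,1)$ and a compact group. So $\mathbf L$ is reductive and has exactly one almost $\Q$-simple factor with noncompact real points. Let $\mathbf H$ be the simply connected cover of this factor.

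The group $\mathbf H(\R)$ acts transitively on $P$ with compact kernel. The preimage $\De$ of $\mathbf G(\Z)$ in $\mathbf H(\Q)$ is a congruence subgroup. Since $\dim\mathbf H\le\dim\mathbf G$, the orbifold $\De\backslash P$ has a spectral gap independent of $P$. It finitely covers $\Ga^0_P\backslash P$, which therefore has at least the same gap.
\end{proof}

\section{Backtracking}\label{sec:Back}

In this section $\Ga$ acts isometrically on a separable geodesic space $X$ whose Gromov products satisfy
\[
(y|z)_x\ge\min\{(y|w)_x,(z|w)_x\}-\delta .
\]
Put $C=2\delta+1$. Fix $x_*\in X$ and a Dirichlet domain $\calF$ for $\Ga$. Let $f:\Hy^n\to X$ be an equivariant Borel map with values in $\Ga x_*$ that equals $x_*$ on the interior of $\calF$. Call a triple $(x,y,z)$ in $\Hy^n$ \emph{folded} if
\[
\min\{d(fx,fy),d(fx,fz)\}\le2(fy|fz)_{fx}+2C .
\]

Let $\sigma$ be a probability measure on $(0,\infty)$ and $g\in G$. Choose, all independently, two radii $r,r'$ with law $\sigma$ and two uniform unit vectors $v,v'$ tangent to $g\Hy^2$ at $go$. Let $p_\sigma(g)$ be the probability that $(go,\exp(rv),\exp(r'v'))$ is folded. This defines a function $p_\sigma:Y\to[0,1]$. The map $f$ is locally constant off a closed null set. So Fubini's theorem and dominated convergence show that $p_\sigma$ is continuous at $m$-a.e.\ point.

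\begin{lemma}\label{lem:Height}
If $\De\le\Ga$ acts elementarily on $X$, then a subgroup of index at most $2$ preserves a continuous function $b:X\times X\to\R$ such that, for all $x,y,z\in X$:
\begin{enumerate}
\item $b(x,y)+b(y,x)\le C$;
\item $b(x,w)\ge d(x,w)-2(y|z)_x-C$ for at least one $w\in\{y,z\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Gromov's classification \cite[\S8.2]{GromovHyp}, either $\De$ has bounded orbits, or a subgroup of index at most $2$ fixes a point $\xi\in\partial X$. For any $c\in X$ we have
\begin{equation}\label{eq:Bus}
d(w,c)-d(x,c)=d(x,w)-2(w|c)_x ,
\end{equation}
and hyperbolicity gives $(w|c)_x\le(y|z)_x+\delta$ for at least one $w\in\{y,z\}$.

In the bounded case, let $h(x)=\sup_{c\in\De x_*}d(x,c)$ and $b(x,y)=h(y)-h(x)$. Then (1) is clear. For (2), apply \eqref{eq:Bus} to a point $c\in\De x_*$ with $d(x,c)\ge h(x)-1$.

In the other case, let $b(x,y)$ be the supremum, over sequences $c_j\to\xi$, of
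\[
\limsup_{j}\big(d(y,c_j)-d(x,c_j)\big).
\]
This function is Lipschitz and invariant. Applying \eqref{eq:Bus} along any one sequence gives (2). If $(c|c')_x>d(x,y)$, then $(y|c)_x$ and $(y|c')_x$ differ by at most $\delta$. With \eqref{eq:Bus} this gives $b(x,y)+b(y,x)\le2\delta$.
\end{proof}

\begin{thm}[Backtracking]\label{thm:Back}
If $\pi_1(Z)$ acts elementarily on $X$, then $\int p_\sigma\,dm_Z\ge1/4$ for every $\sigma$.
\end{thm}

\begin{proof}
Let $\De\le\Ga_P$ and $b$ be given by Lemma \ref{lem:Height}. Choose $g$ according to $\mu_\De$, and let $(x,y,z)$ be the random triple defining $p_\sigma(g)$. It lies in $P$ and is defined up to $\De$.

The vector $v$ is distributed by Liouville measure on the unit tangent bundle of $\De\backslash P$. This measure is preserved by the geodesic flow and by $v\mapsto-v$. Hence $b(fx,fy)$ and $b(fy,fx)$ have the same law. By (1) they cannot both exceed $C$, so $b(fx,fy)\le C$ with probability at least $1/2$.

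Given $g$, the points $y$ and $z$ are independent and identically distributed. By Jensen's inequality, $b(fx,fy)$ and $b(fx,fz)$ are both at most $C$ with probability at least $1/4$. In that event the triple is folded, by (2).
\end{proof}

\noindent Haar measure behaves in the opposite way.

\begin{prop}\label{prop:Diverge}
If $\Ga$ acts non-elementarily on $X$, then $\inf_\sigma\int p_\sigma\,dm=0$.
\end{prop}

\begin{proof}
We use a theorem of Maher and Tiozzo \cite[Thm.\ 1.1]{MT}. For a random walk whose step distribution has full support in $\Ga$, the orbit of $x_*$ converges almost surely to a point of $\partial X$, and the law of that point has no atoms. No moment condition is required.

Choose $x_0$ uniformly in $\calF$, and let $(x_j)_{j\ge0}$ be Brownian motion in $\Hy^n$ sampled at integer times. Its projection to $M$ is stationary and ergodic. Fix a ball $B$ with disjoint $\Ga$-translates. Choose $\eta>0$ so that the transition density is at least $2\eta/\vol(B)$ on $B\times B$.

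We can generate the chain as follows. If $x_j\in\ga B$, then with probability $\eta$ we \emph{mark} the time $j$ and choose $x_{j+1}$ uniformly in $\ga B$. Otherwise we use the remaining part of the transition kernel, which still has positive density everywhere. Almost surely there are infinitely many marked times. Let $\ga_1,\ga_2,\dots$ be the corresponding elements of $\Ga$.

The increments $\ga_l^{-1}\ga_{l+1}$ are independent and identically distributed, have full support, and are independent of $(x_0,\ga_1)$. So $\ga_lx_*$ converges to a point $\xi\in\partial X$ whose law, given $x_0$, has no atoms. Let $\ga(j)$ be the element attached to the first marked time at or after $j$. By stationarity, the law of $d(fx_j,\ga(j)x_*)$ does not depend on $j$.

Now run a second chain $(x_j')$ from $x_0$, conditionally independent of the first. Its limit point is almost surely different from $\xi$. Therefore the Gromov products $(fx_j|fx_j')_{fx_0}$ form a tight family, while $d(fx_0,fx_j)$ and $d(fx_0,fx'_j)$ tend to infinity in probability. So the probability that $(x_0,x_j,x_j')$ is folded tends to $0$.

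Let $\sigma_j$ be the law of $d(x_0,x_j)$. For unit vectors $v,v'$ at a common point of $M$, let $q_j(v,v')$ be the probability of a folded triple when the two radii are drawn independently from $\sigma_j$. We have shown that $q_j\to0$ in measure when the point is uniform in $M$ and $v,v'$ are independent and uniform. The angle $\theta$ between them then has density proportional to $\sin^{n-2}\theta$.

The number $\int p_{\sigma_j}\,dm$ is the integral of $q_j$ against the invariant measure for which $\theta$ is uniform on $[0,\pi]$. This measure is absolutely continuous with respect to the previous one, so the integral tends to $0$.
\end{proof}

\section{Three-Point Rigidity}\label{sec:Three}

We recall a theorem of Burger and Monod \cite{BM,Monod}. Let $\Lambda$ be a lattice in $\SO_0(k,1)$ with $k\ge2$, and let $E$ be a separable Hilbert space with an orthogonal $\Lambda$-action. Integrate a function on $(\partial\Hy^k)^3$ against the visual measures of $\la_0o$, $\la_1o$ and $\la_2o$, for $\la_j\in\Lambda$. This induces an isomorphism from the space of alternating $\Lambda$-equivariant cocycles in $L^\infty((\partial\Hy^k)^3;E)$ onto $H^2_b(\Lambda;E)$.

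Let $\alpha\in H^2_b(\Ga;\R)$ correspond to the boundary cocycle $\bar c$. Write $\nu_x$ for the visual measure of $x$ on $\partial\Hy^n$, and set
\[
c(x_0,x_1,x_2)=\int\bar c\;d\nu_{x_0}\,d\nu_{x_1}\,d\nu_{x_2}.
\]
This is a bounded continuous $\Ga$-invariant cocycle on $\Hy^n$. Its restriction to any $\Ga$-orbit represents $\alpha$.

Fix a cocompact lattice $\Lambda<W_2$, and let $G$ act on $L^2(Y)$ by right translation. Define a bounded equivariant cocycle $c_\Lambda:\Lambda^3\to L^2(Y)$ by
\[
c_\Lambda(\la_0,\la_1,\la_2)(\Ga g)=c(g\la_0o,g\la_1o,g\la_2o).
\]

\begin{thm}[Three-Point Rigidity]\label{thm:Three}
If $c_\Lambda$ is trivial in $H^2_b(\Lambda;L^2(Y))$, then $\alpha=0$.
\end{thm}

\begin{proof}
Since $n\ge3$, the group $G$ is transitive on triples of distinct points of $\partial\Hy^n$. For each such triple, the formula
\[
\Phi(\xi_0,\xi_1,\xi_2)(\Ga g)=\bar c(g\xi_0,g\xi_1,g\xi_2)
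\]
therefore defines an element of $L^2(Y)$. The map $\Phi$ is alternating and $G$-equivariant. Equivariance and transitivity make it bounded and continuous in norm. By Fubini's theorem it satisfies the cocycle identity at almost every quadruple, and so by continuity at every quadruple of distinct points.

We can thus integrate $\Phi$ against any three probability measures without atoms, and the cocycle identity holds for any four such measures. For $\la_j\in\Lambda$, put $\nu_j=\nu_{\la_jo}$, and let $\nu_j'$ be the visual measure of $\la_jo$ on the circle $\partial\Hy^2$. Then $c_\Lambda=\Phi(\nu_0,\nu_1,\nu_2)$. Up to sign, the difference between this and $\Phi(\nu_0',\nu_1',\nu_2')$ is the coboundary of the bounded equivariant cochain
\[
(\la_0,\la_1)\mapsto\Phi(\nu_0,\nu_0',\nu_1')-\Phi(\nu_0,\nu_1,\nu_1').
\]

So the restriction of $\Phi$ to $(\partial\Hy^2)^3$ represents the zero class. By the theorem of Burger and Monod it vanishes almost everywhere. In particular $\Phi$ vanishes at one triple of distinct points, which means that $\bar c=0$ almost everywhere.
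\end{proof}

To apply this we need primitives whose size does not depend on the submanifold.

\begin{lemma}\label{lem:Primitive}
If $\alpha$ restricts to zero on $\Ga_P$, then there is a $\Ga_P$-invariant Borel function $b$ on $P\times P$ with $\|b\|_\infty\le3\|c\|_\infty$ and
\[
c(x,y,z)=b(y,z)-b(x,z)+b(x,y)\qquad(x,y,z\in P).
\]
\end{lemma}

\begin{proof}
On an orbit $\Ga_Pp\subset P$, the cocycle $c$ has a bounded invariant primitive $b_0$. The function $\varphi(\ga)=b_0(p,\ga p)$ satisfies $|\varphi(\ga^j)-j\varphi(\ga)|\le j\|c\|_\infty$ for all $j\ge1$. It is bounded, so $\|b_0\|_\infty\le\|c\|_\infty$.

Choose an equivariant Borel map $x\mapsto\bar x$ from $P$ to the orbit. Then
\[
b(x,y)=b_0(\bar x,\bar y)+c(\bar x,x,y)-c(\bar x,\bar y,y)
\]
has the required properties, by the cocycle identity.
\end{proof}

\section{Concentration}\label{sec:Conc}

\noindent Lemma \ref{lem:Gap} does not give a spectral gap for $Z$ itself, because $\Ga$ need not be congruence. The following consequence of a gap does survive covers of bounded degree.

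Call a sequence of maps $f_i$ from $\Hy^n$ to real Hilbert spaces \emph{controlled} if, for each compact set in $M$, the local Lipschitz constants of the $f_i$ are uniformly bounded on its preimage.

\begin{thm}[Concentration]\label{thm:Conc}
Let $Z_i=\Ga_{P_i}\backslash P_i$ be a generic sequence, and let $\De_i\le\Ga_{P_i}$ have index at most $e$. Let $f_i:\Hy^n\to\calH_i$ be a controlled sequence with $f_i$ invariant under $\De_i$. Then there are a compact set $\Omega\subset M$, constants $R,\kappa>0$, and balls $B_i\subset\calH_i$ of radius $R$ such that
\[
\{x\in\De_i\backslash P_i\ :\ x\text{ lies over }\Omega,\ f_i(x)\in B_i\}
\]
has normalized volume at least $\kappa$ for all large $i$.
\end{thm}

\begin{proof}
By Proposition \ref{prop:Equi}, $\Ga$ is arithmetic. Take $\Ga^0$ and $\la_*$ from Lemma \ref{lem:Gap}. Put $d=e[\Ga^0:\Ga\cap\Ga^0]$, and choose $\epsilon>0$ with $4n\epsilon^2/\la_*\le1/(4d)$.

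Choose a compactly supported $\epsilon$-Lipschitz function $\chi:M\to[0,1]$ such that $\chi^2$ has mean greater than $1/2$. Let $\Omega$ be its support. Choose $r$ so that the local Lipschitz constants of the $f_i$ over $\Omega$ are at most $\epsilon r$.

By Schoenberg's theorem, there is a map $\theta$ from $\calH_i$ to the unit sphere of another Hilbert space with
\begin{equation}\label{eq:Gauss}
\langle\theta(a),\theta(a')\rangle=\exp\big(-\|a-a'\|^2/2r^2\big).
\end{equation}
It is $(1/r)$-Lipschitz. So $u=\chi\cdot(\theta\circ f_i)$ is a $2\epsilon$-Lipschitz, $\De_i$-invariant function on $P_i$. Any two of its values have nonnegative inner product.

The group $\De_i\cap\Ga^0$ has some index $d_i\le d$ in $\Ga^0_{P_i}$. Let $U$ be the average of the corresponding $d_i$ translates of $u$. It is a $2\epsilon$-Lipschitz function on $\Ga^0_{P_i}\backslash P_i$ with the same mean as $u$. All integrals below use normalized volume. Discarding the nonnegative cross terms and using Proposition \ref{prop:Equi}, we get
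\[
\int\|U\|^2\ge\frac1{d_i}\int_{Z_i}\chi^2\ge\frac1{2d}
\]
for large $i$. Applying Lemma \ref{lem:Gap} to each coordinate of $U$ gives
\[
\int\|U\|^2-\Big\|\int U\Big\|^2\le\frac{4n\epsilon^2}{\la_*}\le\frac1{4d}.
\]
Hence $\|\int u\|^2\ge1/(4d)$. Expanding this with \eqref{eq:Gauss}, we find a point $y$ with
\[
\int\chi(x)\exp\big(-\|f_i(x)-f_i(y)\|^2/2r^2\big)\,dx\ge\frac1{4d}.
\]
Take $\kappa=1/(8d)$, define $R$ by $\exp(-R^2/2r^2)=\kappa$, and center $B_i$ at $f_i(y)$.
\end{proof}

Our controlled maps all arise in one way. Fix a finite symmetric generating set $S$ of $\Ga$. Fix a smooth function $\beta\ge0$ on $\Hy^n$ whose $\Ga$-translates form a locally finite partition of unity. For $F:\Ga\to\calH$, set
\[
\widehat F(x)=\sum_{\ga\in\Ga}\beta(\ga^{-1}x)F(\ga).
\]
Suppose $\|F(\ga s)-F(\ga)\|\le A$ for all $\ga\in\Ga$ and $s\in S$. A compact set $\widetilde\Omega\subset\Hy^n$ meets the supports of only finitely many translates of $\beta$. So on $\ga\widetilde\Omega$, both $\|\widehat F-F(\ga)\|$ and the derivative of $\widehat F$ are bounded in terms of $A$ and $\widetilde\Omega$ alone.

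\section{Passage to the limit and proofs of the main theorems}\label{sec:Proofs}

\noindent In each proof we assume that the conclusion fails along a generic sequence $Z_i=\Ga_{P_i}\backslash P_i$. We pass to subsequences without changing notation.

\subsection{Hyperbolic spaces and bounded cohomology}

\begin{proof}[Proof of Theorem \ref{thm:Hyp}]
By Proposition \ref{prop:Diverge}, there is a $\sigma$ with $\int p_\sigma\,dm<1/4$. The function $p_\sigma$ is bounded and $m$-a.e.\ continuous. So Proposition \ref{prop:Equi} gives $\int p_\sigma\,dm_{Z_i}<1/4$ for large $i$. This contradicts Theorem \ref{thm:Back}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Bdd}]
Suppose $\alpha$ restricts to zero on every $\Ga_{P_i}$, and let $b_i$ be given by Lemma \ref{lem:Primitive}. For $\la_0,\la_1\in\Lambda$, let $\tau_i(\la_0,\la_1)$ be the image in $Y$ of the signed measure
\[
b_i(g\la_0o,g\la_1o)\,d\mu_{\Ga_{P_i}}(g).
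\]
Then $|\tau_i(\la_0,\la_1)|\le3\|c\|_\infty\,m_{Z_i}$. The cochain $\tau_i$ is $\Lambda$-equivariant because $\mu_{\Ga_{P_i}}$ is $\Lambda$-invariant. Its coboundary is $c_\Lambda\,m_{Z_i}$.

Since $\Lambda$ is countable, we may assume that each $\tau_i(\la_0,\la_1)$ converges weak-$*$. By Proposition \ref{prop:Equi}, the limit has the form $b(\la_0,\la_1)\,m$ with $\|b(\la_0,\la_1)\|_\infty\le3\|c\|_\infty$. So $b$ is a bounded equivariant cochain with values in $L^2(Y)$. The values of $c_\Lambda$ are continuous functions on $Y$, so the coboundary of $b$ is $c_\Lambda$. Theorem \ref{thm:Three} now gives $\alpha=0$.
\end{proof}

\subsection{Property (T)}

\begin{proof}[Proof of Theorem \ref{thm:T}]
Suppose that $\De_i\le\Ga_{P_i}$ has index at most $e$ and that $Q_i=\Ga/\langle\!\langle\De_i\rangle\!\rangle$ does not have property (T). By Shalom's theorem \cite{Shalom}, $Q_i$ has nonzero reduced first cohomology in some orthogonal representation. Take the harmonic representative of a nonzero class and rescale it. We obtain a cocycle $b_i:\Ga\to\calH_i$, factoring through $Q_i$, with
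\begin{equation}\label{eq:Harm}
\sum_{s\in S}b_i(s)=0,\qquad\sum_{s\in S}\|b_i(s)\|^2=|S|.
\end{equation}

We may assume that the functions $\|b_i\|^2$ converge pointwise on $\Ga$. The limit is conditionally of negative type, so it equals $\|b\|^2$ for a cocycle $b:\Ga\to\calH$. Inner products between values of a cocycle are determined by this function, so $b$ also satisfies \eqref{eq:Harm}. By induction, the mean of $\|b\|^2$ over all words of length $l$ in $S$ is $l$. Thus $b$ is unbounded.

The maps $f_i=\widehat{b_i}$ and $f=\widehat b$ are equivariant for the associated affine actions. We can therefore define continuous functions on $Y$ by
\[
D_{i,t}(\Ga g)=\|f_i(ga_to)-f_i(go)\|,\qquad D_t(\Ga g)=\|f(ga_to)-f(go)\|.
\]
For fixed $t$, convergence of the inner products gives $D_{i,t}\to D_t$ locally uniformly.

\medskip

The sequence $(f_i)$ is controlled, and $f_i$ is $\De_i$-invariant. By Theorem \ref{thm:Conc}, the set $A_i=\{g:f_i(go)\in B_i\}$ has $\mu_{\De_i}$-measure at least $\kappa$ for large $i$.

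Fix an integer $J\ge2/\kappa$, and let $T>0$. By the Cauchy--Schwarz inequality, two of the sets $A_ia_{jT}$ with $1\le j\le J$ meet in measure at least $\kappa^2/2$. So there is a $j\in\{1,\dots,J\}$ such that, for infinitely many $i$,
\[
\int\exp(-D_{i,jT}^2/2)\,dm_{Z_i}\ge\frac{\kappa^2}{2}\exp(-2R^2).
\]
By Proposition \ref{prop:Equi}, the same bound holds for $D_{jT}$ and $m$. Since $T$ is arbitrary,
\begin{equation}\label{eq:NoDecay}
\limsup_{t\to\infty}\int\exp(-D_t^2/2)\,dm>0.
\end{equation}

\medskip

Now let $\theta$ be the map \eqref{eq:Gauss} for $\calH$, with $r=1$. The affine action on $\calH$ induces an orthogonal representation $\pi$ of $\Ga$ on the closed span of $\theta(\calH)$. If $\|b(\ga_l)\|\to\infty$, then $\pi(\ga_l)\to0$ weakly, by \eqref{eq:Gauss}. So $\pi$ has no nonzero invariant vector, and neither does the representation of $G$ induced from $\pi$.

The map $g\mapsto\theta(f(go))$ is a unit vector in the induced representation. The integral in \eqref{eq:NoDecay} is its matrix coefficient at $a_t$. This contradicts the Howe--Moore theorem.
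\end{proof}

\subsection{Infinite quotients}

\begin{proof}[Proof of Theorem \ref{thm:Cover}]
Write $Q=\Ga/N$, and suppose that $\De_i=\Ga_{P_i}\cap N$ has index at most $e$ in $\Ga_{P_i}$. Property (T) passes to quotients, so $Q$ has it by Theorem \ref{thm:T}. By hypothesis there is then a coarse embedding $F:Q\to\calH$. We regard $F$ as a function on $\Ga$.

Apply Theorem \ref{thm:Conc} with $f_i=\widehat F$, and choose a compact set $\widetilde\Omega\subset\Hy^n$ mapping onto $\Omega$. If $x\in\ga\widetilde\Omega$ and $\widehat F(x)\in B_i$, then $F(\ga)$ is within bounded distance of $B_i$. Since $F$ is a coarse embedding, the number of possible images of $\ga$ in $Q$ is bounded independently of $i$.

Let $\nu_i$ be the image of $\mu_{\De_i}$ in $N\backslash G$. After replacing each $P_i$ by a $\Ga$-translate, we may therefore assume that some fixed compact set has $\nu_i$-measure bounded away from $0$. A weak-$*$ limit $\nu$ of the $\nu_i$ is then nonzero, finite and $W_2$-invariant.

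The image of $\nu_i$ in $Y$ converges to $m$. So $\nu$ is bounded above by the Haar measure on $N\backslash G$ that lifts $m$. Its density is thus a nonzero $W_2$-invariant vector in $L^2(N\backslash G)$. By the Howe--Moore theorem this density is constant. Hence $N\backslash G$ has finite volume, although $Q$ is infinite.
\end{proof}

\section{Examples}\label{sec:Exs}

\noindent We first check that the theorems have content and that exceptions do occur.

\begin{ex}
Let $M$ be an arithmetic manifold defined by a quadratic form. It has geodesic submanifolds of every dimension from $2$ to $n-1$. The commensurator of $\Ga$ is dense in $G$, so the translates of any one of them are dense in $M$. Hence $M$ has generic sequences in each of these dimensions.
\end{ex}

\begin{ex}
Millson showed that such an $M$ has a finite cover containing an embedded, two-sided, nonseparating geodesic hypersurface $\Sigma$ \cite{Millson}. Then $\pi_1(\Sigma)$ fixes an edge of the dual tree and dies in a surjection onto $\Z$. So $\Sigma$ is an exception in Theorems \ref{thm:Hyp}, \ref{thm:T} and \ref{thm:Cover}. When $n\ge4$, the infinitely many geodesic submanifolds of $\Sigma$ are exceptions too. This is why ``almost all'' cannot be replaced by ``all but finitely many''.
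\end{ex}

\noindent We end with three applications.

\begin{ex}
Consider a bundle over $M$ whose fiber is a closed surface of genus at least $2$. Suppose its monodromy contains two independent pseudo-Anosov classes. The curve complex is hyperbolic, and its loxodromic isometries are exactly the pseudo-Anosov classes \cite{MaMi}. By Theorem \ref{thm:Hyp}, the monodromy over almost all geodesic submanifolds also contains two independent pseudo-Anosov classes.
\end{ex}

\begin{ex}
The figure-eight knot complement contains infinitely many geodesic surfaces \cite[Cor.\ 1.2]{BFMS}. A $3$-manifold group with property (T) is finite, by \cite{Fujiwara} and geometrization. So Theorem \ref{thm:T} gives a finite list of surfaces with the following property. Every other geodesic surface has nontrivial image under \emph{every} homomorphism from the knot group onto an infinite $3$-manifold group. In particular, one list works for all Dehn fillings with infinite fundamental group.
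\end{ex}

\begin{ex}
Let $n=3$, and let $M'\to M$ be an infinite regular cover whose deck group $Q$ has finite subgroups of bounded order. A finite-area geodesic surface in $M'$ covers a surface $Z$ for which $\pi_1(Z)$ has finite image in $Q$. All surfaces over $Z$ form one $Q$-orbit. If $Q$ satisfies either hypothesis of Theorem \ref{thm:Cover}, then $M'$ contains only finitely many finite-area geodesic surfaces up to deck transformations. This applies when $Q$ is abelian, word hyperbolic, or linear in characteristic zero.
\end{ex}

\end{document}
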